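# Tests of Common Principal Components and Other Hidden Symmetries without Identifiability

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider hypotheses stating that a multivariate distribution is symmetric in an unknown coordinate system. Common principal components, blind source separation models, the dimension of an envelope and the multilinear rank of a tensor are of this form. The chi-squared theory of their likelihood ratio tests breaks down when the coordinate system is weakly identified or unidentified. We prove that the usual critical value, with the usual degrees of freedom, nevertheless remains valid. In a Gaussian shift model this holds in finite samples and in every dimension. For Gaussian covariance and regression models it holds asymptotically, uniformly over the entire null hypothesis. In particular, Flury's test needs no separation of the eigenvalues. Both results follow from a noncentral chi-squared bound for the distance to a minimal variety.

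## 1 Introduction

Many multivariate models reduce the number of parameters by postulating a preferred coordinate system. The common principal components model of Flury (1984), for example, states that $J$ covariance matrices of size $p\times p$ are diagonal in one unknown orthonormal basis. Blind source separation (Pham and Cardoso, 2001) and structural autoregressions with several volatility regimes (Lanne et al., 2010) allow a non-orthogonal basis. Envelope models (Cook et al., 2010) postulate an unknown subspace that carries the whole regression effect. Such models are checked by comparing a likelihood ratio with a chi-squared quantile.

This calibration assumes that the coordinate system is identified. For common principal components, any two axes must have distinct variances in at least one group; see also Hallin et al. (2013). At ties the null hypothesis is a singular variety, and near them the convergence is not uniform. The consequences can be serious. Drton (2009) showed that chi-squared critical values can be too small at singularities, and Paindaveine et al. (2020) showed that the classical test for the leading principal direction over-rejects when eigenvalues are close. To our knowledge, it has remained open whether Flury's test, or the test for the envelope dimension, keeps its level without identifiability.

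A positive answer is known for the rank of a matrix with Kronecker-structured noise, where eigenvalue inequalities are available (Schott, 1984; Cragg and Donald, 1997; Guggenberger et al., 2012). Hoekstra and Windmeijer (2026) give a recent refinement. For other hypotheses one can enlarge the critical value by projection, or change the test (Wasserman et al., 2020; Sturma et al., 2024). The geometric bound of Andrews and Mikusheva (2016) depends on the maximal curvature of the hypothesis, which is infinite at conical points.

Our question is motivated in part by Muehlmann et al. (2020), who extended Virta and Nordhausen (2021) to spatial data. They test a latent dimension through the residual block of a joint diagonalization. They show that this block can be replaced by the corresponding block of the noise in the true coordinates, whether or not the individual components are identified. The replacement still requires the signals to be separated from the noise. For the hypotheses considered here, we avoid the need for separation by adding the noise gradually and tracking the squared distance to the null set. The only term that can then inflate the statistic is the mean curvature of the hypothesis, and symmetry forces this term to vanish.

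We first obtain a finite-sample bound for the distance from a Gaussian vector to any minimal variety, singular or not. Among smooth submanifolds, the bound characterizes the minimal ones. The closest result we know is that of Klartag (2018), who proved the same inequality for the zero set of a holomorphic map $\mathbb C^n\to\mathbb C^c$, with $2c$ degrees of freedom. Our bound covers all complex analytic sets of pure dimension, and also real varieties. We then show that every hidden symmetry hypothesis is minimal for the Fisher metric, and we deduce that Wilks's critical value is uniformly valid.

The geometric ingredients have a history. The notion of minimal set and its stability under limits are due to White (2016). Our treatment of the squared distance follows Ambrosio and Soner (1996), and the comparison is in the spirit of Heintze and Karcher (1978). That symmetry produces minimal submanifolds goes back to Hsiang and Lawson (1971). Heaton et al. (2022) proved minimality for the smooth manifold of tensors of fixed multilinear rank.

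Section 2 describes the hypotheses and the test statistic. Section 3 contains the results and their applications, and Section 4 discusses their limits. All proofs are in the appendix.

## 2 Setup and Model

Let $V$ be a real vector space of dimension $N$, and let the parameter set $\Theta\subseteq V$ be open. A Lie group $G$, with Lie algebra $\mathfrak g$, acts linearly on $V$ and preserves $\Theta$. Given a compact subgroup $K\subseteq G$, let
$$F=\{\theta\in V: g\theta=\theta \text{ for all } g\in K\},\qquad Z=(G\cdot F)\cap\Theta .$$
We are interested in testing

$$H_0:\ \theta\in Z,\quad\text{that is, $\theta$ is invariant under some conjugate of $K$.}$$

For common principal components, $\theta=(\Sigma_1,\dots,\Sigma_J)$, the group $G=O(p)$ acts by $\Sigma_j\mapsto B\Sigma_jB^T$, and $K$ consists of the diagonal sign matrices. Then $F$ is the space of tuples of diagonal matrices.

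Let $\ell_n$ be the log-likelihood and $\mathcal I_n$ the Fisher information of the whole sample. We work under the following two conditions.

**Condition 1.** The set $Z$ is non-empty and closed in $\Theta$, and every point of $\Theta$ has a compact stabilizer in $G$.

**Condition 2.** The information $\mathcal I_n$ is a smooth Riemannian metric on $\Theta$ that is invariant under $G$.

The closedness and compactness in Condition 1 are automatic when $G$ is compact. The invariance in Condition 2 holds whenever the action is induced by transformations of the data. Neither condition requires the coordinate system to be identified.

The dimension of the hypothesis and the usual number of degrees of freedom are
$$d=\max_{\theta\in F}\dim(F+\mathfrak g\theta),\qquad k=N-d, \tag{1}$$
and we assume $k\ge1$. The test statistic is
$$\Lambda_n=2\Big\{\sup_{\Theta}\ell_n-\sup_{Z}\ell_n\Big\}.$$
The test rejects when $\Lambda_n$ exceeds $\chi^2_{k,1-\alpha}$, the $1-\alpha$ quantile of $\chi^2_k$.

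**Remark 1.** Evaluating the likelihood in the true coordinate system bounds $\Lambda_n$ by a statistic with $N-\dim F$ degrees of freedom. This is the projection bound. For common principal components with $p=10$ and $J=2$, it has 90 degrees of freedom instead of $k=45$, which raises the 5% critical value from 61.7 to 113.1. We show that none of this increase is needed.

We use a notion of minimality that makes sense at singular points. A closed subset $Z$ of a Riemannian manifold is called **$d$-minimal** if the following holds: whenever $f$ is smooth and $f|_Z$ has a local maximum at $z\in Z$, the sum of the $d$ smallest eigenvalues of $\operatorname{Hess}f(z)$ is at most zero. These are the $(d,0)$-sets of White (2016).

## 3 Theory and Methodology

### 3.1 Finite-Sample Tests

Consider first the Gaussian shift model $Y=\theta+\sigma\varepsilon$, where $\varepsilon\sim N(0,I_N)$ and $\sigma$ is known. For a non-empty closed set $Z\subseteq\mathbb R^N$, write $\delta(x)=\operatorname{dist}(x,Z)^2$. The likelihood ratio statistic for $\theta\in Z$ is $\delta(Y)/\sigma^2$. We write $\le_{st}$ for the stochastic order and $\chi^2_k(\lambda)$ for a chi-squared variable with noncentrality $\lambda$.

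**Proposition 3.1.** *Let $Z\subseteq\mathbb R^N$ be $d$-minimal and let $k=N-d\ge1$. Then, for all $\theta\in\mathbb R^N$ and $\sigma>0$,*
$$\delta(Y)/\sigma^2\ \le_{st}\ \chi^2_k\big(\delta(\theta)/\sigma^2\big). \tag{2}$$
*In particular, $P_\theta\{\delta(Y)>\sigma^2\chi^2_{k,1-\alpha}\}\le\alpha$ for every $\theta\in Z$.*

Equality holds in (2) for affine subspaces of dimension $d$. The next proposition shows that minimality is the right assumption.

**Proposition 3.2.** *Suppose that (2) holds for all $\theta$ and $\sigma$, and that $Z$ coincides near $z$ with a smooth submanifold of codimension $k$. Then its mean curvature vanishes at $z$. A closed smooth submanifold of codimension $k$ without boundary satisfies (2) for all $\theta$ and $\sigma$ if and only if its mean curvature vanishes everywhere.*

We now connect minimality with the hypotheses of Section 2.

**Proposition 3.3.** *Assume that Condition 1 holds, and let $d$ be given by (1). Then $Z$ is $d$-minimal for every smooth $G$-invariant Riemannian metric on $\Theta$.*

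Thus (2) holds for every hidden symmetry hypothesis with $G$ compact and acting orthogonally. The first two cases below are of this kind.

**Corollary 3.1.** *The bound (2) holds in each of the following cases.*

*(a) The set $Z$ consists of the commuting $J$-tuples of symmetric $p\times p$ matrices, with the Frobenius norm, and $k=(J-1)p(p-1)/2$. Here*
$$\delta(Y)=\min_{B\in O(p)}\sum_{j=1}^J\|\operatorname{off}(B^TY_jB)\|^2$$
*is the off-diagonal residual of orthogonal joint diagonalization.*

*(b) The set $Z$ consists of the real $p_1\times\dots\times p_L$ tensors of multilinear rank at most $(r_1,\dots,r_L)$, where $r_j\le p_j$ and $r_j\le\prod_{i\ne j}r_i$, and*
$$k=\prod_jp_j-\prod_jr_j-\sum_jr_j(p_j-r_j).$$

*(c) The set $Z$ is a closed complex analytic subset of $\mathbb C^n=\mathbb R^{2n}$ of pure complex codimension $c$, and $k=2c$.*

Case (c) includes the closure of the set of complex tensors of a given rank. If $\sigma^2$ is replaced by an independent estimate distributed as $\sigma^2\chi^2_\nu/\nu$, then (2) shows that the usual $F$-test has level $\alpha$.

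### 3.2 Asymptotic Tests

We return to a general likelihood and let $Z_0\subseteq Z$ be the set over which uniformity is sought. We need the usual quadratic approximation of the unrestricted model.

**Condition 3.** For every sequence $\theta_n\in Z_0$, there are invertible linear maps $A_n:\mathbb R^N\to V$ with the following properties in the coordinates $\theta=\theta_n+A_nx$.

(i) Every ball eventually lies in the parameter set, and $\mathcal I_n$ converges to the Euclidean metric in $C^1$ on compact sets.

(ii) Under $\theta_n$, there are random vectors $X_n\xrightarrow{d}N(0,I_N)$ such that, for every $R>0$,
$$\sup_{|x|\le R}\Big|2\big\{\sup_\Theta\ell_n-\ell_n(\theta_n+A_nx)\big\}-|X_n-x|^2\Big|\xrightarrow{p}0 .$$

This condition places no restriction on the shape of $Z$. Our main asymptotic result is the following.

**Proposition 3.4.** *Assume that Conditions 1–3 hold. Then, for every $\alpha\in(0,1)$,*
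$$\limsup_{n\to\infty}\ \sup_{\theta\in Z_0}P_\theta\big(\Lambda_n>\chi^2_{k,1-\alpha}\big)\le\alpha. \tag{3}$$
*If $\Lambda_n\xrightarrow{d}\chi^2_k$ at one point of $Z_0$, then the supremum in (3) converges to $\alpha$.*

### 3.3 Gaussian Models as Special Examples

In the *covariance model*, we observe independent matrices $S_1,\dots,S_J$ with $n_jS_j\sim W_p(n_j,\Sigma_j)$, and $\min_jn_j\to\infty$. In the *regression model*, we observe independent vectors $y_i\sim N_p(\beta x_i,\Sigma)$, $i=1,\dots,n$, where the fixed design $D=(x_1,\dots,x_n)^T$ has full column rank $m$. The covariance matrices are positive definite and otherwise arbitrary, and $p$, $J$ and $m$ are fixed. Unknown group means or an intercept can be removed by centering.

**Corollary 3.2.** *The bound (3) holds with $Z_0=Z$, the entire null hypothesis, in each of the following cases.*

| Model | Null hypothesis | $k$ |
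|---|---|---|
| (a) Covariance, $J\ge2$ | The $\Sigma_j$ share $q$ orthonormal eigenvectors, $1\le q\le p$ | $(J-1)q(2p-q-1)/2$ |
| (b) Covariance, $J\ge3$ | $\Sigma_j=B\Delta_jB^T$ with $B$ invertible and all $\Delta_j$ diagonal | $(J-2)p(p-1)/2$ |
| (c) Regression | The columns of $\beta$ lie in a $q$-dimensional invariant subspace of $\Sigma$, $0\le q<p$ | $m(p-q)$ |

With $q=p$, case (a) is the test of Flury (1984), whose statistic is
$$\Lambda_n=\min_{B\in O(p)}\sum_{j=1}^Jn_j\log\frac{\det\operatorname{diag}(B^TS_jB)}{\det S_j}.$$
Smaller values of $q$ give the partial model of Flury (1987). Case (b) tests the source separation model of Pham and Cardoso (2001). It is also the hypothesis of a common impact matrix across volatility regimes, here with observed regimes and innovations. Case (c) states that the envelope dimension is at most $q$ (Cook et al., 2010).

The eigenvalues may be tied, may approach each other at any rate, or may tend to zero or infinity. When the proportions $n_j/\sum_i n_i$ have positive limits, or $D^TD/n$ has a positive definite limit, the classical theory gives a $\chi^2_k$ limit at identified points. The asymptotic size of these tests is then exactly $\alpha$.

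### 3.4 Estimation of the Latent Dimension

In the regression model, let $q(\theta)$ be the envelope dimension and let $\Lambda_{n,r}$ be the statistic of case (c) with $q=r$. The customary sequential estimator is
$$\hat q=\min\{r\in\{0,\dots,p-1\}:\Lambda_{n,r}\le\chi^2_{m(p-r),1-\alpha}\},$$
with $\min\emptyset=p$. Its error guarantee turns out to hold however weak the regression effects are.

**Corollary 3.3.** *We have $\limsup_{n\to\infty}\sup_{\theta\in\Theta}P_\theta\{\hat q>q(\theta)\}\le\alpha$.*

## 4 Concluding Remarks

We have shown that likelihood ratio tests of hidden symmetries need no identifiability condition to control their level. The unknown coordinate system may be counted as fully estimated in the degrees of freedom even when the data carry no information about it. The same conclusion holds for any other hypothesis that is minimal for the Fisher metric, since the proof of Proposition 3.4 uses only this property.

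The results have limits. The statistic must be computed at a global optimum, because a local optimum gives a larger value. The alternative is the unrestricted model, so tests between two nested singular hypotheses are not covered. Neither are constraints that do not express a symmetry, such as an ordering of the eigenvalues or the white noise hypothesis of Muehlmann et al. (2020). Finally, the guarantee for Wishart likelihoods is asymptotic, and their exact finite-sample size remains to be determined.

## Appendix A Proofs for the Gaussian Shift Model

The following lemma says that the squared distance to $Z$ accumulates noise in at most $k$ directions.

**Lemma A.1.** *Let $Z\subseteq\mathbb R^N$ be $d$-minimal and let $k=N-d$. Then $|\nabla\delta|^2=4\delta$ almost everywhere, and $\Delta\delta\le2k$ in the sense of distributions.*

### *Proof of Lemma A.1*

Let $u=\delta/2$. The function
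$$u(x)-|x|^2/2=\inf_{z\in Z}\big(|z|^2/2-\langle x,z\rangle\big)$$
is concave. By Alexandrov's theorem, $u$ has a second-order Taylor expansion at almost every $x$, with a Hessian $Q(x)$ whose eigenvalues are at most one. Moreover, the distributional Hessian of $u$ is $Q(x)\,dx$ plus a negative semidefinite singular measure (Evans and Gariepy, 2015, Sections 6.3 and 6.4). It is therefore enough to bound $\operatorname{tr}Q(x)$.

Fix such an $x$ and a nearest point $z\in Z$. Since $u\le|\cdot-z|^2/2$ with equality at $x$, we have $\nabla u(x)=x-z$. This gives the first claim.

For every $z'\in Z$,
$$u(x+z'-z)\le|x-z|^2/2=u(x).$$
Expanding the left-hand side shows that, for any $\eta>0$, the polynomial
$$f(z')=\langle\nabla u(x),z'-z\rangle+\tfrac12(z'-z)^T\{Q(x)-\eta I_N\}(z'-z)$$
is non-positive on $Z$ near $z$. It vanishes at $z$, so $f|_Z$ has a local maximum there. By $d$-minimality, and letting $\eta\to0$, the $d$ smallest eigenvalues of $Q(x)$ have a non-positive sum. Each of the other $k$ eigenvalues is at most one. Hence $\operatorname{tr}Q(x)\le k$. ∎

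### *Proof of Proposition 3.1*

Let $\varphi$ be bounded, continuous and non-decreasing on $[0,\infty)$. For $t>0$ and $a\ge0$, set
$$w(t,a)=\mathbb E\,\varphi\{t\chi^2_k(a/t)\}=\sum_{j\ge0}e^{-a/(2t)}\frac{\{a/(2t)\}^j}{j!}\,\mathbb E\,\varphi(t\chi^2_{k+2j}).$$
The last expectation is non-decreasing in $j$. Termwise differentiation shows that $w_a\ge0$, and that $w_a$ and $w_{aa}$ are bounded when $t$ is bounded away from zero. The function $w(t,|b|^2)$, $b\in\mathbb R^k$, is the Gaussian convolution of $\varphi(|b|^2)$ and solves the heat equation. Therefore
$$w_t=2a\,w_{aa}+k\,w_a .$$

Let $v(t,x)=w\{t,\delta(x)\}$. The function $\delta$ is locally Lipschitz and $\Delta\delta$ is a measure, so the chain rule applies in the sense of distributions. By Lemma A.1 and $w_a\ge0$,
$$\Delta v=w_a\,\Delta\delta+w_{aa}|\nabla\delta|^2\le2k\,w_a+4\delta\,w_{aa}=2v_t. \tag{4}$$

Let $\phi_s$ be the density of $N(\theta,sI_N)$, and define
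$$h(t)=\int\phi_{\sigma^2-t}(x)\,v(t,x)\,dx,\qquad 0<t<\sigma^2 .$$
The function $v$ is bounded and $v_t=O(1+|x|^2)$, locally uniformly in $t$. A cutoff argument thus allows us to test (4) against a Gaussian density, which gives
$$h'(t)=\int\big(\phi_{\sigma^2-t}\,v_t-\tfrac12v\,\Delta\phi_{\sigma^2-t}\big)\,dx\ge0 .$$
By dominated convergence, $h(t)\to\mathbb E\,\varphi\{\delta(Y)\}$ as $t\downarrow0$, and $h(t)\to w\{\sigma^2,\delta(\theta)\}$ as $t\uparrow\sigma^2$. Hence $\mathbb E\,\varphi\{\delta(Y)\}\le w\{\sigma^2,\delta(\theta)\}$ for all such $\varphi$, which is (2). ∎

### *Proof of Proposition 3.2*

Let $\nu$ be a unit normal at $z$, with principal curvatures $\kappa_1,\dots,\kappa_d$, and let $x=z+r\nu$ for a small $r>0$. Then $\delta$ is smooth near $x$. The Hessian of $\delta/2$ at $x$ has the eigenvalue one with multiplicity $k$, and its other eigenvalues are $-r\kappa_i/(1-r\kappa_i)$.

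Taking expectations in (2) with $\theta=x$ gives
$$\delta(x)+\tfrac12\sigma^2\Delta\delta(x)+o(\sigma^2)=\mathbb E\,\delta(x+\sigma\varepsilon)\le\delta(x)+k\sigma^2 .$$
Letting $\sigma\to0$ yields $\sum_i\kappa_i/(1-r\kappa_i)\ge0$, and letting $r\to0$ yields $\sum_i\kappa_i\ge0$. The same argument for $-\nu$ gives $\sum_i\kappa_i=0$.

Conversely, on a submanifold with zero mean curvature, the Laplace–Beltrami operator applied to $f$ equals the trace of $\operatorname{Hess}f$ over the tangent space. This trace is non-positive at a local maximum of $f|_Z$, and it is at least the sum of the $d$ smallest eigenvalues. So $Z$ is $d$-minimal, and Proposition 3.1 applies. ∎

### *Proof of Proposition 3.3*

Suppose that $f|_Z$ has a local maximum at $z$. As $G$ acts by isometries and preserves $Z$, we may assume that $z\in F$. We construct a subspace $E$ with $\dim E\ge d$ on which $\operatorname{Hess}f(z)$ has non-positive trace. A superscript $K$ denotes the subspace of $K$-fixed vectors.

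Let $H\supseteq K$ be the stabilizer of $z$, with Lie algebra $\mathfrak h$. Since $H$ is compact, we can write $\mathfrak g=\mathfrak h\oplus\mathfrak m$ with $\mathfrak m$ invariant under $\operatorname{Ad}(H)$. The map $\xi\mapsto\xi z$ is an $H$-equivariant isomorphism from $\mathfrak m$ onto $\mathfrak gz$. Let $S$ be the orthogonal complement of $\mathfrak gz$ for the metric at $z$. Decompose $S$ into mutually orthogonal irreducible $H$-subspaces, and let $W$ be the sum of those that contain a non-zero $K$-fixed vector. Then $W$ is $H$-invariant and contains $S^K$. We set
$$E=\mathfrak gz\oplus W .$$

*Step 1: the trace over $E$ is non-positive.* For a smooth curve $c$ in $Z$ with $c(0)=z$, velocity $e$ and covariant acceleration $a$ at zero, the inequality $(f\circ c)''(0)\le0$ reads
$$\operatorname{Hess}f(e,e)\le-df(a). \tag{5}$$
Moreover, $df$ vanishes on $F$, because $z+te\in Z$ for $e\in F$ and small $|t|$. In particular, $df$ vanishes on every $H$-fixed vector.

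Consider the curves $t\mapsto\exp(t\xi)z$, $\xi\in\mathfrak m$. Their acceleration is an $H$-equivariant quadratic function of the velocity $\xi z$. Its sum over an orthonormal basis of $\mathfrak gz$ does not depend on the basis, and is therefore $H$-fixed. Summing (5) over this basis shows that the trace of $\operatorname{Hess}f$ over $\mathfrak gz$ is non-positive.

Next, let $U$ be one of the irreducible summands of $W$, and take a unit vector $e\in U^K$. For $h\in H$ and small $|t|$, the point $z+the=h(z+te)$ lies in $Z$. If $a$ is the covariant acceleration of $t\mapsto z+te$, then that of $t\mapsto z+the$ is $ha$. The Haar average of $ha$ is $H$-fixed, so averaging (5) gives
$$\int_H\operatorname{Hess}f(he,he)\,dh\le0 .$$
The operator $\int_H(he)\otimes(he)\,dh$ on $U$ is symmetric, commutes with $H$ and has trace one. By irreducibility it equals $I_U/\dim U$. Hence the trace of $\operatorname{Hess}f$ over $U$ is non-positive. Adding the summands proves the claim.

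*Step 2: $\dim E\ge d$.* Taking $K$-fixed vectors in $V=\mathfrak mz\oplus S$ gives $F=\mathfrak m^Kz\oplus S^K$. For $\xi\in\mathfrak m^K$, the element $\exp\xi$ commutes with $K$ and so preserves $F$. By the inverse function theorem, the points $\exp(\xi)(z+s)$, with $\xi\in\mathfrak m^K$ and $s\in S^K$ small, fill a neighborhood of $z$ in $F$.

The set of $\theta\in F$ with $\dim(F+\mathfrak g\theta)=d$ is dense in $F$, since it contains the set where some non-zero polynomial does not vanish. It is also invariant under $\exp(\mathfrak m^K)$. Consequently, there are arbitrarily small $s\in S^K$ with
$$\dim\{F+\mathfrak g(z+s)\}=d .$$
For small $s$, continuity gives $F=\mathfrak m^K(z+s)\oplus S^K$. Also, $\mathfrak h(z+s)=\mathfrak hs\subseteq W$. It follows that
$$F+\mathfrak g(z+s)\subseteq\mathfrak m(z+s)+W ,$$
and so $d\le\dim\mathfrak m+\dim W=\dim E$.

By Step 1 and Ky Fan's inequality, the $\dim E$ smallest eigenvalues of $\operatorname{Hess}f(z)$ have a non-positive mean. By Step 2, the mean of the $d$ smallest is no larger. ∎

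### *Proof of Corollary 3.1*

For (a), take $G=O(p)$ and let $K$ be the diagonal sign matrices. Then $\dim F=Jp$. For antisymmetric $\xi$ and diagonal $\theta_1$ with distinct entries, the commutator $[\xi,\theta_1]$ is off-diagonal and vanishes only if $\xi=0$. Hence $d=Jp+p(p-1)/2$.

For (b), take $G=\prod_jO(p_j)$, and let $K$ be generated by the reflections $\operatorname{diag}(I_{r_j},-I_{p_j-r_j})$, each acting on one mode. Then $F$ is the space of $r_1\times\dots\times r_L$ cores. Block-diagonal generators preserve $F$. For a generic core, the unfolding along mode $j$ has rank $r_j$, so the off-diagonal generators of that mode contribute $r_j(p_j-r_j)$ dimensions. The contributions of different modes are orthogonal to each other and to $F$. Hence $d=\prod_jr_j+\sum_jr_j(p_j-r_j)$.

In both cases, Propositions 3.3 and 3.1 apply.

For (c), we use two published facts. A complex analytic set of pure real dimension $d$ is locally area-minimizing, and hence is the support of a stationary $d$-dimensional varifold (Federer, 1965). The support of such a varifold is $d$-minimal (White, 2016, Section 2). Proposition 3.1 then applies with $d=2n-2c$. ∎

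## Appendix B Proofs for a General Likelihood

### *Proof of Proposition 3.4*

Let $c=\chi^2_{k,1-\alpha}$. Choose a subsequence and points $\theta_n\in Z_0$ along which $P_{\theta_n}(\Lambda_n>c)$ converges to the left-hand side of (3). Set
$$Z_n=\{x\in\mathbb R^N:\theta_n+A_nx\in Z\}.$$
Then $0\in Z_n$. By Condition 2 and Proposition 3.3, $Z_n$ is $d$-minimal for $\mathcal I_n$.

The functions $\operatorname{dist}(\cdot,Z_n)$ are 1-Lipschitz and vanish at zero. Along a further subsequence, they converge locally uniformly to a function $\rho$. Let $Z_\infty=\{\rho=0\}$, which contains zero. The Lipschitz property gives $\rho\le\operatorname{dist}(\cdot,Z_\infty)$. Taking limit points of nearest points in $Z_n$ gives the reverse inequality. Hence $\rho=\operatorname{dist}(\cdot,Z_\infty)$.

We claim that $Z_\infty$ is $d$-minimal for the Euclidean metric. Let $f|_{Z_\infty}$ have a local maximum at $z$. Subtracting $|\cdot-z|^4$ from $f$ does not change the Hessian at $z$, so we may assume that $z$ is the unique maximizer on $Z_\infty\cap\bar B$ for a closed ball $\bar B$ centered at $z$. For large $n$, the set $Z_n\cap\bar B$ is compact and non-empty. Let $z_n$ maximize $f$ on it.

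Since $\operatorname{dist}(z,Z_n)\to0$, every limit point $z'$ of $(z_n)$ satisfies $f(z')\ge f(z)$, and it lies in $Z_\infty\cap\bar B$. Thus $z_n\to z$, and $z_n$ is eventually a local maximizer of $f|_{Z_n}$. By Condition 3(i), the Christoffel symbols of $\mathcal I_n$ tend to zero. The eigenvalues of the $\mathcal I_n$-Hessian of $f$ at $z_n$ therefore converge to those of the Euclidean Hessian at $z$. The defining inequality passes to the limit, which proves the claim.

On the event $|X_n|\le R/2$ and for large $n$, a nearest point of $Z_n$ to $X_n$ exists and has norm at most $R$, because $0\in Z_n$. As $X_n$ is tight, Condition 3(ii) gives
$$\Lambda_n\le\operatorname{dist}(X_n,Z_n)^2+o_p(1).$$
The right-hand side converges in distribution to $\operatorname{dist}(\varepsilon,Z_\infty)^2$, where $\varepsilon\sim N(0,I_N)$. By the portmanteau theorem and Proposition 3.1 with $\theta=0\in Z_\infty$,
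$$\lim_nP_{\theta_n}(\Lambda_n>c)\le P\{\operatorname{dist}(\varepsilon,Z_\infty)^2\ge c\}\le P(\chi^2_k\ge c)=\alpha .$$
This proves (3). For the last statement, bound the supremum from below by the rejection probability at the given point. ∎

### *Proof of Corollary 3.2*

We first verify Condition 3 along an arbitrary sequence of parameters. Symmetric matrices carry the Frobenius norm.

In the covariance model, let $\Sigma_{j,n}$ be the true values and $\eta_j=(2/n_j)^{1/2}$. Define the coordinates $x_j$ and the statistics $X_j$ by
$$\Sigma_j=\Sigma_{j,n}^{1/2}(I+\eta_jx_j)\Sigma_{j,n}^{1/2},\qquad S_j=\Sigma_{j,n}^{1/2}(I+\eta_jX_j)\Sigma_{j,n}^{1/2}.$$
The Fisher metric is
$$\sum_j\frac{n_j}2\operatorname{tr}\{(\Sigma_j^{-1}d\Sigma_j)^2\}=\sum_j\operatorname{tr}\big[\{(I+\eta_jx_j)^{-1}dx_j\}^2\big].$$
The first expression is invariant under congruence by $GL(p)$, and the second converges to the Euclidean metric in $C^1$ on compact sets. The law of $(X_1,\dots,X_J)$ does not depend on the $\Sigma_{j,n}$, and it converges to the standard normal law. With $R_j=(I+\eta_jx_j)^{-1}(I+\eta_jX_j)$, the deviance in Condition 3(ii) is
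$$\sum_jn_j(\operatorname{tr}R_j-\log\det R_j-p)=\sum_j\|X_j-x_j\|^2+O_p\big(\max_jn_j^{-1/2}\big),$$
uniformly over bounded $x$.

In the regression model, let $\eta=(2/n)^{1/2}$ and write
$$\beta=\beta_n+\Sigma_n^{1/2}b\,(D^TD)^{-1/2},\qquad\Sigma=\Sigma_n^{1/2}(I+\eta x)\Sigma_n^{1/2}.$$
The Fisher metric is invariant under $(\beta,\Sigma)\mapsto(B\beta,B\Sigma B^T)$, and in these coordinates it equals
$$\operatorname{tr}\{db^T(I+\eta x)^{-1}db\}+\operatorname{tr}\big[\{(I+\eta x)^{-1}dx\}^2\big].$$
Let $(\hat b,X)$ be the coordinates of the maximum likelihood estimator. Then $\hat b$ is standard normal and independent of $n(I+\eta X)\sim W_p(n-m,I)$. With $R=(I+\eta x)^{-1}(I+\eta X)$, the deviance is
$$\operatorname{tr}\{(\hat b-b)^T(I+\eta x)^{-1}(\hat b-b)\}+n(\operatorname{tr}R-\log\det R-p).$$
This equals $\|\hat b-b\|^2+\|X-x\|^2+O_p(n^{-1/2})$ on bounded sets. Conditions 2 and 3 thus hold in both models, with $Z_0=Z$.

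It remains to identify the groups and to compute $k$.

For (a), take $G=O(p)$ and $K=\{\operatorname{diag}(\pm1,\dots,\pm1,I_{p-q})\}$. Then $F$ consists of the tuples that are block diagonal, with $q$ blocks of size one and one block of size $p-q$. Its codimension is $Jc$, where $c=q(2p-q-1)/2$ is the number of index pairs outside the blocks. Block-diagonal generators preserve $F$. The other $c$ generators give independent directions outside $F$ when the blocks of $\Sigma_1$ have disjoint spectra. Hence $k=(J-1)c$.

For (b), take $G=GL(p)$ and let $K$ be the diagonal sign matrices. Stabilizers are compact because they are closed and preserve $\Sigma_1$. The set $Z$ is closed because it is defined by the equations $\Sigma_i\Sigma_1^{-1}\Sigma_j=\Sigma_j\Sigma_1^{-1}\Sigma_i$. At a diagonal tuple, the $(a,b)$ entry of $\xi\Sigma_j+\Sigma_j\xi^T$ is $\xi_{ab}\Sigma_{j,bb}+\xi_{ba}\Sigma_{j,aa}$. For each pair $a<b$, these vectors generically span two of the $J$ available dimensions. Hence $k=(J-2)p(p-1)/2$.

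For (c), take $G=O(p)$ and $K=\{\operatorname{diag}(I_q,\pm I_{p-q})\}$. Then $F$ consists of the pairs for which the last $p-q$ rows of $\beta$ vanish and $\Sigma$ is block diagonal. Its codimension is $(m+q)(p-q)$. The off-diagonal generators contribute $q(p-q)$ dimensions when the two blocks of $\Sigma$ have disjoint spectra. Hence $k=m(p-q)$.

Proposition 3.4 now gives the result. ∎

### *Proof of Corollary 3.3*

There is nothing to prove if $q(\theta)=p$. If $q(\theta)=r<p$, then $\theta$ satisfies the hypothesis of Corollary 3.2(c) with $q=r$, and $\hat q>r$ implies $\Lambda_{n,r}>\chi^2_{m(p-r),1-\alpha}$. The claim follows by applying (3) to each of the finitely many values of $r$. ∎

## References

Ambrosio, L. and Soner, H. M. (1996). Level set approach to mean curvature flow in arbitrary codimension. *Journal of Differential Geometry* 43.

Andrews, I. and Mikusheva, A. (2016). A geometric approach to nonlinear econometric models. *Econometrica* 84.

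Cook, R. D., Li, B. and Chiaromonte, F. (2010). Envelope models for parsimonious and efficient multivariate linear regression. *Statistica Sinica* 20.

Cragg, J. G. and Donald, S. G. (1997). Inferring the rank of a matrix. *Journal of Econometrics* 76.

Drton, M. (2009). Likelihood ratio tests and singularities. *Annals of Statistics* 37.

Evans, L. C. and Gariepy, R. F. (2015). *Measure Theory and Fine Properties of Functions*, revised edition. CRC Press.

Federer, H. (1965). Some theorems on integral currents. *Transactions of the American Mathematical Society* 117.

Flury, B. (1984). Common principal components in k groups. *Journal of the American Statistical Association* 79.

Flury, B. (1987). Two generalizations of the common principal component model. *Biometrika* 74.

Guggenberger, P., Kleibergen, F., Mavroeidis, S. and Chen, L. (2012). On the asymptotic sizes of subset Anderson–Rubin and Lagrange multiplier tests in linear instrumental variables regression. *Econometrica* 80.

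Hallin, M., Paindaveine, D. and Verdebout, T. (2013). Optimal rank-based tests for common principal components. *Bernoulli* 19.

Heaton, A., Kozhasov, K. and Venturello, L. (2022). Minimality of tensors of fixed multilinear rank. *Linear and Multilinear Algebra*.

Heintze, E. and Karcher, H. (1978). A general comparison theorem with applications to volume estimates for submanifolds. *Annales scientifiques de l'École Normale Supérieure* 11.

Hoekstra, J. and Windmeijer, F. (2026). Best feasible conditional critical values for a more powerful subvector Anderson–Rubin test. arXiv:2601.17843.

Hsiang, W.-Y. and Lawson, H. B. (1971). Minimal submanifolds of low cohomogeneity. *Journal of Differential Geometry* 5.

Klartag, B. (2018). Eldan's stochastic localization and tubular neighborhoods of complex-analytic sets. *Journal of Geometric Analysis* 28.

Lanne, M., Lütkepohl, H. and Maciejowska, K. (2010). Structural vector autoregressions with Markov switching. *Journal of Economic Dynamics and Control* 34.

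Muehlmann, C., Bachoc, F., Nordhausen, K. and Yi, M. (2020). Test of the latent dimension of a spatial blind source separation model. arXiv:2011.01711.

Paindaveine, D., Remy, J. and Verdebout, T. (2020). Testing for principal component directions under weak identifiability. *Annals of Statistics* 48.

Pham, D.-T. and Cardoso, J.-F. (2001). Blind separation of instantaneous mixtures of nonstationary sources. *IEEE Transactions on Signal Processing* 49.

Schott, J. R. (1984). Optimal bounds for the distributions of some test criteria for tests of dimensionality. *Biometrika* 71.

Sturma, N., Drton, M. and Leung, D. (2024). Testing many constraints in possibly irregular models using incomplete U-statistics. *Journal of the Royal Statistical Society, Series B* 86.

Virta, J. and Nordhausen, K. (2021). Determining the signal dimension in second order source separation. *Statistica Sinica* 31.

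Wasserman, L., Ramdas, A. and Balakrishnan, S. (2020). Universal inference. *Proceedings of the National Academy of Sciences* 117.

White, B. (2016). Controlling area blow-up in minimal or bounded mean curvature varieties. *Journal of Differential Geometry* 102.
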